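\documentclass[a4paper, reqno, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{conj}[lem]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ctop}{c_{\mathrm{top}}}

\begin{document}

\title{Weight-monodromy without perfectoid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We give a short proof of Scholze's theorem that the weight-monodromy conjecture holds for smooth set-theoretic complete intersections in projective smooth toric varieties over $p$-adic fields. The passage to characteristic $p$ takes place in one smooth projective family over a two-dimensional base, and rests on a polynomial identity and Abhyankar's lemma. Perfectoid rings, almost mathematics and alterations are not used.
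\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a local field whose residue field has $q$ elements and characteristic $p$, and fix a prime $\ell\neq p$. An $\ell$-adic representation $V$ of the absolute Galois group $G_F$ has a nilpotent monodromy operator $N$, and hence a monodromy filtration. We call $V$ \emph{monodromy-pure of weight $w$} if, for every $j$, the eigenvalues of every geometric Frobenius element on $\gr^N_jV$ are algebraic numbers all of whose complex absolute values equal $q^{(w+j)/2}$. This property holds if and only if it holds over a given finite extension of $F$. It passes to direct summands, and the twist $V(1)$ has it with weight $w-2$. For a scheme $Y$ of finite type over $F$ we write $H^i(Y)=H^i(Y_{\bar F},\Q_\ell)$.

\begin{conj}[Deligne, \cite{DeligneICM}]\label{WMC} If $Y$ is proper and smooth over $F$, then $H^i(Y)$ is monodromy-pure of weight $i$ for all $i$.
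\end{conj}

Deligne, \cite{WeilII}, proved this for varieties coming from a family over a curve over $\F_q$. Our aim is a simple proof of the main theorem of Scholze's paper \cite{Scholze}, which is Theorem 9.6 there.

\begin{thm}\label{Main} Let $k$ be a finite extension of $\Q_p$, and let $X$ be a projective smooth toric variety over $k$. Conjecture \ref{WMC} holds for every smooth geometrically connected closed subvariety $Y\subset X$ which is a set-theoretic complete intersection.
\end{thm}

Throughout, $\cO$ is the ring of integers of $k$, with uniformizer $\varpi$ and residue field $\F_q$. As in \cite{Scholze}, toric varieties are normal and their tori are split.

Scholze approximates $Y$ by a variety of characteristic $p$. In order to compare the cohomology of the two, he constructs perfectoid spaces, proves the almost purity theorem, and deduces that tilting preserves \'etale sites. We approximate $Y$ by a variety of characteristic $0$ instead, so that an ordinary morphism does the comparing.

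Let us describe the argument for a smooth hypersurface $Y=\{f=0\}\subset\PP^r$. Let $\varphi$ raise the coordinates of $\PP^r$ to the $q$-th power. For each $\nu\geq 0$, an explicit recursion produces a form $g_\nu$ with coefficients in $\cO[t^{\pm1}]$ such that, for integral $x$ and for \emph{every} $m>\nu$,
\[
|g_\nu(\varpi^{1/q^m},x)|\leq 1\quad\Longrightarrow\quad |f(\varphi^m(x))|\leq|\varpi|^{\nu+1}\ .
\]
The condition on the left is unaffected by adding to $g_\nu$ a form with coefficients in $\cO[t]$. By Bertini's theorem, we can therefore arrange that the family of hypersurfaces $\{g_\nu=0\}$ has smooth fibre over $\F_q(t)$. Let $Z_m$ be its fibre at $t=\varpi^{1/q^m}$. As $m$ grows, the curves $t^{q^m}=\varpi$ in $\Spec\cO[t]$ become more and more tangent to the curve $\varpi=0$, on which Deligne's theorem applies. Abhyankar's lemma then shows that $Z_m$ satisfies the conjecture for large $m$. On the other hand, $\varphi^m$ maps $Z_m$ into a small tube around $Y$. By a theorem of Huber this gives a map $H^i(Y)\to H^i(Z_m)$, and Poincar\'e duality splits it.

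On a general toric variety the linear systems have base points. For a single equation, a toric blowup removes this obstacle. We reduce to a single equation by the Cayley trick, which replaces $f_1,\ldots,f_c$ by $\sum y_jf_j$ on a projective bundle.

Beyond standard facts on \'etale cohomology and toric varieties, the proof uses Deligne's theorem and two theorems of Huber, stated below as Theorems \ref{Deligne} and \ref{Huber}. All three are also inputs to \cite{Scholze}. We use no result of \cite{Scholze}, and we do not need de Jong's alterations. The tilting equivalence and the almost purity theorem are bypassed, and we make no claim to reprove them.

All earlier proofs of Theorem \ref{Main} that we know go through tilting. There are other approaches to the foundations, due to Kedlaya and Liu, \cite{KL}, and to Bhatt and Scholze, \cite{BS}. Binda, Kato and Vezzani, \cite{BKV}, gave a motivic form of Scholze's argument for scheme-theoretic complete intersections, which also covers $p$-adic cohomology; it was streamlined in \cite{BGV} and \cite{BV}. Scholze's method was adapted to torsion coefficients by K.~Ito, \cite{KItoTorsion}, and to complete intersections in abelian varieties by Wear, \cite{Wear}. Nakkajima, \cite{Nakkajima}, treats a different class of varieties without perfectoid spaces, assuming that the log special fibre of a semistable model lifts to characteristic $0$.

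Several of the ideas below are borrowed. The plan of approximating $Y$ along the toric Frobenius lift, and then concluding by Huber's theorem and Poincar\'e duality, is Scholze's. He credits Rapoport with the suggestion to reach equal characteristic through a very ramified base change. Lemma \ref{Approx} is an explicit finite-level counterpart of \cite[Lemma 6.5]{Scholze}. It is motivated by the division by a primitive Witt vector in \cite[\S 3]{KL}, and its starting identity is an instance of Dwork's lemma, cf.\ \cite[Ch.~VII]{Lazard}. Proposition \ref{Families} is in the spirit of the close local fields of Krasner and Deligne, \cite{DeligneClose}, and of the specialization arguments that Terasoma, \cite{Terasoma}, and T.~Ito, \cite{TIto}, use in equal characteristic. The toric resolution of a general hypersurface goes back to Khovanskii, \cite{Khovanskii}. The Cayley trick is classical; see \cite{Mavlyutov} for the toric case.

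\section{An approximation lemma}

By a valued extension of $k$ we mean a field $K\supset k$ with a valuation $|\cdot|$ of any rank, written multiplicatively, such that $|\cO|\leq 1$ and $|\varpi|<1$. Roots of values are taken in the divisible hull of the value group. We write $x=(x_0,\ldots,x_r)$ and $x^{q^m}=(x_0^{q^m},\ldots,x_r^{q^m})$.

\begin{lem}\label{Approx} Let $f\in\cO[x]$ be homogeneous of degree $d\geq1$. There are polynomials $g_\nu\in\cO[t^{\pm1}][x]$, $\nu\geq0$, homogeneous of degree $dq^\nu$ in $x$, with the following property. Let $K$ be a valued extension of $k$, let $m>\nu$, and let $\tau\in K$ satisfy $\tau^{q^m}=\varpi$. If $z\in K^{r+1}$ satisfies $|z_i|\leq 1$ for all $i$ and $|g_\nu(\tau,z)|\leq1$, then
\[
|f(z^{q^m})|\leq|\varpi|^{\nu+1}\ .
\]
\end{lem}

\begin{proof} Grade the ring $R=\cO[x,y_0,y_1,\ldots]$ by $\deg x_i=1$ and $\deg y_j=dq^j$. Let $\varphi$ be the $\cO$-algebra endomorphism of $R$ which raises each variable to the $q$-th power. For $s\in R$ we have $\varphi(s)\equiv s^q$ modulo $\varpi$, and hence $\varphi(s)^{q^i}\equiv s^{q^{i+1}}$ modulo $\varpi^{i+1}$. We can therefore define $s_m\in R$ by $s_0=f$ and
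\[
s_m=y_{m-1}^q+\sum_{j<m}\frac{\varphi(s_j)^{q^{m-1-j}}-s_j^{q^{m-j}}}{\varpi^{m-j}}\ .
\]
By induction, $s_m$ is homogeneous of degree $dq^m$, and
\begin{equation}\label{Shape}
s_m-y_{m-1}^q\in\cO[x,y_0,\ldots,y_{m-2}]\qquad(m\geq1)\ .
\end{equation}
Moreover,
\begin{equation}\label{Ghost}
f(x^{q^m})+\sum_{j<m}\varpi^{j+1}y_j^{q^{m-j}}=\sum_{j\leq m}\varpi^js_j^{q^{m-j}}\ .
\end{equation}
Indeed, one gets \eqref{Ghost} from the identity for $m-1$ by applying $\varphi$ and adding $\varpi^my_{m-1}^q$. Now define the $g_j$ recursively by
\begin{equation}\label{Recursion}
t^{q^j}g_j=s_j(x,g_0,\ldots,g_{j-1})\ .
\end{equation}

Let $\tau$ and $z$ be as in the statement, and put $b_j=g_j(\tau,z)$ and $\rho_j=|b_j|^{1/q^j}$. We claim that $|b_j|\leq1$ for all $j\leq\nu$. Call $j$ a record if $\rho_j>\max(1,\rho_0,\ldots,\rho_{j-1})$. If $j$ is a record, then by \eqref{Shape} and homogeneity each monomial of $s_{j+1}-y_j^q$, evaluated at $(z,b_0,b_1,\ldots)$, has absolute value at most
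\[
\max(1,\rho_0,\ldots,\rho_{j-1})^{q^{j+1}}<|b_j|^q\ .
\]
So \eqref{Recursion} gives $\rho_{j+1}=\rho_j/|\tau|>\rho_j$, and $j+1$ is a record too. If the claim failed, the first $j$ with $|b_j|>1$ would be a record, and then so would $\nu$. This contradicts $|b_\nu|\leq1$.

Finally, evaluate \eqref{Ghost} at $x=z$, with $y_j=b_j$ for $j\leq\nu$ and $y_j=0$ for $j>\nu$. For $j\leq\nu$, the value of $s_j$ is $\tau^{q^j}b_j$, so the $j$-th term on the right is $\varpi^{j+1}b_j^{q^{m-j}}$. These terms cancel the sum on the left, which leaves
\[
f(z^{q^m})=\sum_{\nu<j\leq m}\varpi^js_j^{q^{m-j}}\ .
\]
All the variables have been given integral values, so $|s_j|\leq1$, and the lemma follows.
\end{proof}

\begin{rem} Modulo $\varpi$, the $g_j$ are the coordinates of $f([x])/([t]-\varpi)$ in the ring of $\cO$-Witt vectors of $\F_q[t^{\pm1},x]$. This explains the recursion, but it will not be used.
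\end{rem}

\section{Varieties close to characteristic $p$}

We need Deligne's theorem in the following form. It is \cite[Th\'eor\`eme 1.8.4]{WeilII} for the higher direct images of $\Q_\ell$, which are pure by the Weil conjectures.

\begin{thm}[Deligne]\label{Deligne} Let $Z$ be a smooth projective scheme over a dense open subset of $\Spec\F_q[t]$. Then its base change to $\F_q((t))$ satisfies Conjecture \ref{WMC}.
\end{thm}

The conclusion spreads to nearby fibres of characteristic $0$.

\begin{prop}\label{Families} Let $\delta\in\cO[t]$ be nonzero modulo $\varpi$, let $S=\Spec\cO[t][\delta^{-1}]$, and let $h:\cZ\to S$ be smooth and projective. For all sufficiently large integers $e$, setting $t=\varpi^{1/e}$ defines a $k(\varpi^{1/e})$-point of $S$, and the fibre of $\cZ$ at this point satisfies Conjecture \ref{WMC}.
\end{prop}

\begin{proof} Fix $i$, and let $\cF$ be the lisse sheaf $R^ih_\ast\Z_\ell$ modulo torsion. We first construct a regular local base, containing both kinds of fibres, on which $\cF$ is tame.

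Choose a finite \'etale cover $S'\to S$ trivializing $\cF/\ell$. The local ring $\cO[t]_{(\varpi)}$ has infinite residue field, so every finite \'etale algebra over it is generated by one element. After replacing $\delta$ by a multiple which is still nonzero modulo $\varpi$, and scaling the generator by a power of $\delta$, we may thus assume that $S'$ is given by an equation $Q(y)=0$, where $Q\in\cO[t][y]$ is monic and has separable reduction over $\F_q(t)$. This reduction has a root in the ring of integers of some finite separable extension $\F_{q'}((u))$ of $\F_q((t))$. Let $\cO'$ be the unramified extension of $\cO$ with residue field $\F_{q'}$. Lift the root to $y_0\in\cO'[[u]]$, lift $t$ to $\tau\in u\cO'[[u]]$, and make $\cO'[[u]]$ an $\cO[t]$-algebra by $t\mapsto\tau$. Then $\varpi$ divides $Q(y_0)$, while $\delta\,Q'(y_0)$ is nonzero modulo $\varpi$, say of order $b$ in $u$. Put
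\[
A=\cO'[[u,s]]/(\varpi-u^{2b}s)\ .
\]
This is a complete regular local ring of dimension $2$, with maximal ideal $\mathfrak m=(u,s)$ and residue field $\F_{q'}$. In $A$, the element $\delta\,Q'(y_0)$ is $u^b$ times a unit. Hence $\delta$ is invertible in $A[u^{-1}]$, and
\[
Q(y_0)\in u^{2b}sA\subset Q'(y_0)^2\mathfrak m\ .
\]
By Hensel's lemma, $Q$ has a root in $A$. We thus have a map $\Spec A[u^{-1}]\to S$ which factors through $S'$. It follows that $\pi_1(\Spec A[u^{-1}])$ acts on the stalk of $\cF$ through a pro-$\ell$-group.

Let $A^{\mathrm{sh}}$ be the strict henselization of $A$. By Abhyankar's lemma, \cite[XIII, 5.3]{SGA1}, the maximal pro-$\ell$-cover of $A^{\mathrm{sh}}[u^{-1}]$ is obtained by adjoining the $\ell$-power roots of $u$. So $\cF\otimes\Q_\ell$ gives a representation $V$ of the Galois group
\[
\Gamma=\Z_\ell(1)\rtimes G_{\F_{q'}}
\]
of $A^{\mathrm{sh}}[u^{-1},u^{1/\ell^\infty}]$ over $A[u^{-1}]$.

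For $\epsilon\in u\cO'[[u]]$, the quotient $A/(s-\epsilon)$ is a complete discrete valuation ring with uniformizer $u$ and residue field $\F_{q'}$. Let $F_\epsilon$ be its fraction field. By proper base change, $H^i(\cZ_{F_\epsilon})$ is the pullback of $V$ along $G_{F_\epsilon}\to\Gamma$. This map is the quotient corresponding to $F_\epsilon^{\mathrm{ur}}(u^{1/\ell^\infty})$. Thus it restricts to the $\ell$-adic tame character on inertia, and it maps the set of geometric Frobenius elements onto a coset of $\Z_\ell(1)$ which does not depend on $\epsilon$. Consequently, whether $H^i(\cZ_{F_\epsilon})$ is monodromy-pure of weight $i$ is independent of $\epsilon$.

For $\epsilon=0$ we have $F_0=\F_{q'}((u))$, and monodromy-purity holds by Theorem \ref{Deligne}. For $e>2b$ we may take $\epsilon=\tau^e/u^{2b}$. Then $A/(s-\epsilon)=\cO'[[u]]/(\varpi-\tau^e)$, which is finite modulo $\varpi$. So $F_\epsilon$ is a finite extension of $k$ in which $t^e=\varpi$ and $\delta\neq0$. As monodromy-purity descends along the finite extension $F_\epsilon/k(\varpi^{1/e})$, we are done.
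\end{proof}

\section{Hypersurfaces in toric varieties}

Let $C$ be the completion of $\bar k$. For a scheme $W$ of finite type over a finite extension of $k$ inside $\bar k$, we denote by $W^\ad$ the adic space associated with $W_C$. The two preceding sections combine to give the following statement, in which $D$ may be singular.

\begin{prop}\label{Toric} Let $P$ be a projective toric variety of dimension $n+1$ over $k$, with torus $T$, and let $D\subset P$ be the closure of a nonempty hypersurface in $T$. Let $U\subset P^\ad$ be an open neighborhood of $D^\ad$. Then there are a finite extension $k'/k$, a nonempty smooth projective $k'$-scheme $Z$ of pure dimension $n$, and a morphism $\psi:Z\to P_{k'}$, such that:
\begin{enumerate}
\item[{\rm (i)}] $Z$ satisfies Conjecture \ref{WMC};
\item[{\rm (ii)}] on each component of $Z$, the map $\psi$ is generically finite onto its image;
\item[{\rm (iii)}] $\psi(Z^\ad)\subset U$.
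\end{enumerate}
\end{prop}

\begin{proof} Let $M$ be the character lattice of $T$, and write $\chi^u$ for the character attached to $u\in M$. On any toric scheme, let $\varphi$ be the finite endomorphism given by $\chi^u\mapsto\chi^{qu}$. Choose an equation $f\in\cO[M]$ for $D\cap T$ and an integer $a$ with $q^a\geq n+1$. Let $\Delta$ be the Newton polytope of $f\circ\varphi^a$. It is $q^a$ times a lattice polytope, and it has positive dimension because $f$ is not a monomial. If $u_0,\ldots,u_r$ are its lattice points, then
\[
f\circ\varphi^a=\lambda(\chi^{u_0},\ldots,\chi^{u_r})
\]
for a linear form $\lambda\in\cO[x_0,\ldots,x_r]$.

Take the normal fan of the Minkowski sum of $\Delta$ and the polytope of an ample divisor on $P$, and refine it to a smooth projective fan, \cite[Theorem 11.1.9]{CLS}. This defines a smooth projective toric scheme $P'$ over $\cO$, with a morphism $\rho:P'_k\to P$ which is the identity on $T$. For each cone $\sigma$ of the new fan there is a vertex $v$ of $\Delta$ with $\Delta-v\subset\sigma^\vee$. The functions $\chi^{u_j-v}$ are then regular on the chart of $\sigma$, and one of them is $1$. Hence we get a morphism
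\[
\mu=(\chi^{u_0}:\ldots:\chi^{u_r}):P'\to\PP^r_\cO\ ,\qquad \mu\circ\varphi=\varphi\circ\mu\ .
\]
The orbit $O_\sigma$ is the torus with character lattice $\sigma^\perp\cap M$. On it, the $\chi^{u_j-v}$ with $u_j$ in the face $\Delta_\sigma=\Delta\cap(v+\sigma^\perp)$ are distinct characters, and the others vanish.

\begin{lem}\label{Bertini} Over any field, let $G$ be a general form of a given positive degree on $\PP^r$. Then $\mu^\ast G$ has nonzero differential at each of its zeros, and it does not vanish at any torus-fixed point of $P'$.
\end{lem}

\begin{proof} Fix $\sigma$, and let $j=\dim\Delta_\sigma$. The face $\Delta_\sigma$ contains the points $v+q^aw_i$ for some linearly independent $w_1,\ldots,w_j\in M$. As $j\leq q^a$, it contains the parallelepiped $v+\sum[0,1]w_i$. So the lattice points of $\Delta_\sigma-v$ generate $M\cap\sum\mathbb{R}w_i$, which is a direct summand of $\sigma^\perp\cap M$. This means that $\mu|_{O_\sigma}$ is the projection of a torus onto a direct factor, followed by an immersion. By Bertini's theorem for immersions, which is valid in all characteristics, a general hypersurface is transverse to each of the finitely many smooth subvarieties $\mu(O_\sigma)$, and misses those of dimension $0$. The maps $O_\sigma\to\mu(O_\sigma)$ are smooth, so at each of its zeros $\mu^\ast G$ has nonzero differential already along the orbit.
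\end{proof}

Next we choose the precision of the approximation. Let $D'\subset P'_k$ be the zero locus of $\mu^\ast\lambda$. The coefficients of $\lambda$ at the vertices of $\Delta$ are nonzero, so the divisor $D'$ contains no orbit. It is therefore the closure of $D'\cap T$, and $\rho\varphi^a(D')\subset D$. Normalize homogeneous coordinates on $\PP^r$ by $\max|x_i|=1$, and put
\[
U_\nu=\{z\in (P'_k)^\ad\mid |\lambda(\mu(z))|\leq|\varpi|^{\nu+1}\}\ .
\]
These are quasicompact open subsets which decrease to $(D')^\ad$. By compactness of the constructible topology, we can fix $\nu$ with $\rho\varphi^a(U_\nu)\subset U$.

Let $g_\nu$ be the form which Lemma \ref{Approx} attaches to $\lambda$. Consider $G=g_\nu+h$, where $h\in\cO[t][x]$ is homogeneous of degree $q^\nu$ in $x$. Since $\F_q[t]$ is infinite, the reductions of these $G$ modulo $\varpi$ are Zariski dense among the forms of degree $q^\nu$ over $\F_q(t)$. Choose $h$ so that the reduction of $G$ satisfies the conclusion of Lemma \ref{Bertini}, and let
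\[
\cZ=\{\mu^\ast G=0\}\subset P'\times_\cO\Spec\cO[t^{\pm1}]\ .
\]
The points of $\cZ$ which are torus-fixed, or at which the relative differential of $\mu^\ast G$ vanishes, form a closed subset. Its image in $\Spec\cO[t^{\pm1}]$ is closed and does not contain the prime $(\varpi)$. So for some $\delta\in t\cO[t]$, nonzero modulo $\varpi$, the restriction of $\cZ$ to $\cO[t][\delta^{-1}]$ is smooth and projective and avoids the fixed points. By Proposition \ref{Families}, there is $m>\nu$ such that $\tau=\varpi^{1/q^m}$ is not a zero of $\delta$ and the fibre $Z$ of $\cZ$ at $t=\tau$ satisfies (i). We set
\[
k'=k(\tau)\ ,\qquad\psi=\rho\circ\varphi^{a+m}|_Z\ .
\]

The scheme $Z$ is a smooth divisor in $P'_{k'}$. It is nonempty, because $\mu(P'_{k'})$ is projective of dimension $\dim\Delta>0$. Every boundary divisor of $P'_{k'}$ contains a fixed point, so every component of $Z$ meets $T$. This gives (ii). Finally, let $z\in Z^\ad$, and let $x$ be normalized coordinates of $\mu(z)$ in the residue field of $z$. Then $|g_\nu(\tau,x)|=|h(\tau,x)|\leq1$. Lemma \ref{Approx} shows that $\varphi^m(z)\in U_\nu$, which gives (iii).
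\end{proof}

\section{The weight-monodromy conjecture}

To turn Proposition \ref{Toric} (iii) into a map on cohomology, we use two results of Huber. Part (i) below is \cite[Theorems 3.7.2 and 3.8.1]{HuberBook}. Part (ii) is \cite[Theorem 3.6]{HuberFiniteness}, in the form recalled in \cite[Theorem 1.1]{KItoUniform}. It uses that $C$ has characteristic $0$, and it has no smoothness hypothesis.

\begin{thm}[Huber]\label{Huber} Let $W$ be a proper scheme over a finite extension of $k$.
\begin{enumerate}
\item[{\rm (i)}] For all $j\geq1$, the natural map $H^\ast(W_C,\Z/\ell^j)\to H^\ast(W^\ad,\Z/\ell^j)$ on \'etale cohomology is an isomorphism.
\item[{\rm (ii)}] For every closed subscheme $D\subset W$, there is a quasicompact open neighborhood $U\subset W^\ad$ of $D^\ad$ such that the restriction $H^\ast(U,\Z/\ell)\to H^\ast(D^\ad,\Z/\ell)$ is an isomorphism.
\end{enumerate}
\end{thm}

By the five lemma, the same $U$ works for all $\Z/\ell^j$. Also, $U$ is stable under an open subgroup of $G_k$. Indeed, it is a finite union of rational subsets, and the functions defining these can be perturbed so as to be defined over a finite extension of $k$.

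We can now prove the main theorem. We write $\int_W$ for the trace map on the top cohomology of a smooth projective equidimensional $W$.

\begin{proof}[Proof of Theorem \ref{Main}] Let $d=\dim Y$, and let $c$ be the codimension of $Y$ in $X$. Replacing $Y\subset X$ by $Y\times\{\mathrm{pt}\}\subset X\times\PP^2$, we may assume that $c\geq2$. By hypothesis, $Y$ is the zero set of a section $f=(f_1,\ldots,f_c)$ of a sum of line bundles $\cE=L_1\oplus\ldots\oplus L_c$, with all $f_j\neq 0$. Let $\pi:P\to X$ be the bundle of rank one quotients of $\cE$, with tautological sequence
\[
0\to\cK\to\pi^\ast\cE\to\cO_P(1)\to0\ .
\]
Each $L_j$ comes from a torus-invariant divisor, so $P$ is a projective smooth toric variety, \cite[\S 7.3]{CLS}. Let $D\subset P$ be the zero locus of the image of $\pi^\ast f$ in $\cO_P(1)$. In fibre coordinates, $D$ is given by $\sum y_jf_j=0$. It has pure dimension $n=d+2c-2$.

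Over $X\setminus Y$, the divisor $D$ is a $\PP^{c-2}$-bundle. The rest of $D$ is $B=\pi^{-1}(Y)$, which has dimension $d+c-1<n$. So $D$ is geometrically irreducible. It meets the torus of $P$, because over a geometric point where no $f_j$ vanishes, the equation $\sum y_jf_j=0$ has a solution with all $y_j\neq0$.

Choose $U\subset P^\ad$ for $D$ as in Theorem \ref{Huber} (ii), and then choose $\psi:Z\to P_{k'}$ as in Proposition \ref{Toric}. Enlarge $k'$ so that $G_{k'}$ stabilizes $U$. With coefficients $\Z/\ell^j$, we have maps
\[
H^\ast(D_C)\cong H^\ast(D^\ad)\cong H^\ast(U)\xrightarrow{\ \psi^\ast\ }H^\ast(Z^\ad)\cong H^\ast(Z_C)\ .
\]
Passing to the limit over $j$ and inverting $\ell$ gives a $G_{k'}$-equivariant ring homomorphism
\[
\gamma:H^\ast(D)\to H^\ast(Z)\ ,
\]
whose composite with the restriction $H^\ast(P)\to H^\ast(D)$ is $\psi^\ast$. The space $H^{2n}(D)(n)$ is one-dimensional, as $D$ is geometrically irreducible. By Proposition \ref{Toric} (ii), the $n$-th power of an ample class on $P$ has positive degree on $Z$. Hence
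\begin{equation}\label{Top}
\int_Z\circ\,\gamma:H^{2n}(D)(n)\to\Q_\ell\quad\text{is an isomorphism.}
\end{equation}

It remains to find the cohomology of $Y$ inside that of $D$.

\begin{lem}\label{Cayley} Let $e=\ctop(\cK)\in H^{2c-2}(P)(c-1)$. There are $G_k$-equivariant maps
\[
\alpha:H^i(Y)\to H^{i+2c-2}(D)(c-1)
\]
such that $\alpha(a)\alpha(b)=\alpha(ab)\,e|_D$ for all $a,b\in H^\ast(Y)$. Moreover, $\alpha(a)\,e|_D\neq0$ for every nonzero $a\in H^{2d}(Y)$.
\end{lem}

\begin{proof} On $D$, the section $\pi^\ast f$ takes values in $\cK$, and its zero set is $B$. Pulling back the cycle class of the zero section of $\cK$ along it, we get a Galois invariant class with supports
\[
\theta\in H^{2c-2}_B(D)(c-1)\ .
\]
Its image under the map $\iota:H^\ast_B(D)\to H^\ast(D)$ is $e|_D$. Recall that $H_B^\ast(D)$ is a module over $H^\ast(B)$, that $\iota$ is $H^\ast(D)$-linear, and that $\iota$ followed by restriction to $B$ is $H^\ast(B)$-linear. Define $\alpha(a)=\iota(\theta\cdot\pi^\ast a)$. Then $\alpha(b)|_B=e|_B\cdot\pi^\ast b$, and so
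\[
\alpha(a)\alpha(b)=\iota(\theta\cdot\pi^\ast a\cdot e|_B\cdot\pi^\ast b)=\alpha(ab)\,e|_D\ .
\]

Let $\eta$ be an ample class on $X$. As $Y$ is geometrically connected, it suffices to prove the last assertion for $a=\eta^d|_Y$. In that case $\alpha(a)\,e|_D$ is the restriction to $D$ of the class $e^2\pi^\ast\eta^d$ on $P$. The class $\xi=c_1(\cO_P(1))$ comes from $H^2_D(P)(1)$, so it annihilates every class that restricts to zero on $D$. It is thus enough to see that $\xi e^2\pi^\ast\eta^d\neq0$. The tautological sequence shows that $\xi e=\pi^\ast\ctop(\cE)$, and that $e$ restricts to $(-\xi)^{c-1}$ on the fibres of $\pi$. Therefore
\[
\int_P\xi e^2\pi^\ast\eta^d=(-1)^{c-1}\int_X\ctop(\cE)\,\eta^d\ .
\]
The zero set $Y$ of $f$ has codimension equal to the rank of $\cE$, so $\ctop(\cE)$ is a positive multiple of the class of $Y$. Hence the right-hand side is nonzero.
\end{proof}

Put $\beta=\gamma\circ\alpha:H^i(Y)\to H^{i+2c-2}(Z)(c-1)$. By Lemma \ref{Cayley} and \eqref{Top}, the linear form $a\mapsto\int_Z\gamma(\alpha(a)\,e|_D)$ on the line $H^{2d}(Y)(d)$ equals $\kappa\int_Y$ for some $\kappa\neq0$. Since $\gamma$ is multiplicative, we obtain
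\[
\int_Z\beta(a)\beta(b)=\kappa\int_Yab\qquad\text{for all } a\in H^i(Y),\ b\in H^{2d-i}(Y)(d)\ .
\]
By Poincar\'e duality on $Y$, there is a unique map $\beta':H^{i+2c-2}(Z)(c-1)\to H^i(Y)$ such that
\[
\kappa\int_Y\beta'(z)\,b=\int_Zz\,\beta(b)\qquad\text{for all } b\in H^{2d-i}(Y)(d)\ .
\]
It is $G_{k'}$-equivariant, and $\beta'\circ\beta$ is the identity. So $H^i(Y)$ is a direct summand of the $G_{k'}$-representation $H^{i+2c-2}(Z)(c-1)$. The latter is monodromy-pure of weight $i$ by Proposition \ref{Toric} (i), and the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS}
B.~Bhatt and P.~Scholze.
\newblock Prisms and prismatic cohomology.
\newblock {\em Ann. of Math. (2)}, 196:1135--1275, 2022.

\bibitem{BGV}
F.~Binda, M.~Gallauer, and A.~Vezzani.
\newblock Motivic monodromy and $p$-adic cohomology theories.
\newblock {\em J. Eur. Math. Soc.}, 2025. doi:10.4171/JEMS/1634.

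\bibitem{BKV}
F.~Binda, H.~Kato, and A.~Vezzani.
\newblock On the $p$-adic weight-monodromy conjecture for complete intersections in toric varieties.
\newblock {\em Invent. Math.}, 2025. doi:10.1007/s00222-025-01344-x.

\bibitem{BV}
F.~Binda and A.~Vezzani.
\newblock A motivic approach to rational $p$-adic cohomologies.
\newblock arXiv:2508.16196.

\bibitem{CLS}
D.~Cox, J.~Little, and H.~Schenck.
\newblock {\em Toric varieties}, volume 124 of {\em Graduate Studies in Mathematics}.
\newblock American Mathematical Society, 2011.

\bibitem{DeligneICM}
P.~Deligne.
\newblock Th\'eorie de Hodge. I.
\newblock In {\em Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 1}, pages 425--430. Gauthier-Villars, 1971.

\bibitem{WeilII}
P.~Deligne.
\newblock La conjecture de Weil. II.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 52:137--252, 1980.

\bibitem{DeligneClose}
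P.~Deligne.
\newblock Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$.
\newblock In {\em Repr\'esentations des groupes r\'eductifs sur un corps local}, pages 119--157. Hermann, 1984.

\bibitem{SGA1}
A.~Grothendieck.
\newblock {\em Rev\^etements \'etales et groupe fondamental (SGA 1)}, volume 224 of {\em Lecture Notes in Mathematics}.
\newblock Springer, 1971.

\bibitem{HuberBook}
R.~Huber.
\newblock {\em \'Etale cohomology of rigid analytic varieties and adic spaces}.
\newblock Aspects of Mathematics, E30. Vieweg, 1996.

\bibitem{HuberFiniteness}
R.~Huber.
\newblock A finiteness result for direct image sheaves on the \'etale site of rigid analytic varieties.
\newblock {\em J. Algebraic Geom.}, 7:359--403, 1998.

\bibitem{KItoUniform}
K.~Ito.
\newblock Uniform local constancy of \'etale cohomology of rigid analytic varieties.
\newblock arXiv:2008.07794.

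\bibitem{KItoTorsion}
K.~Ito.
\newblock On a torsion analogue of the weight-monodromy conjecture.
\newblock {\em Doc. Math.}, 26:1729--1770, 2021.

\bibitem{TIto}
T.~Ito.
\newblock Weight-monodromy conjecture over equal characteristic local fields.
\newblock {\em Amer. J. Math.}, 127:647--658, 2005.

\bibitem{KL}
K.~Kedlaya and R.~Liu.
\newblock Relative $p$-adic Hodge theory: foundations.
\newblock {\em Ast\'erisque}, 371, 2015.

\bibitem{Khovanskii}
A.~G. Khovanskii.
\newblock Newton polyhedra and toroidal varieties.
\newblock {\em Funct. Anal. Appl.}, 11:289--296, 1977.

\bibitem{Lazard}
M.~Lazard.
\newblock {\em Commutative formal groups}, volume 443 of {\em Lecture Notes in Mathematics}.
\newblock Springer, 1975.

\bibitem{Mavlyutov}
A.~R. Mavlyutov.
\newblock Cohomology of complete intersections in toric varieties.
\newblock {\em Pacific J. Math.}, 191:133--144, 1999.

\bibitem{Nakkajima}
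Y.~Nakkajima.
\newblock A wide class of new examples where the monodromy-weight conjecture holds.
\newblock arXiv:2612.24613.

\bibitem{Scholze}
P.~Scholze.
\newblock Perfectoid spaces.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 116:245--313, 2012.

\bibitem{Terasoma}
T.~Terasoma.
\newblock Monodromy weight filtration is independent of $\ell$.
\newblock arXiv:math/9802051.

\bibitem{Wear}
P.~Wear.
\newblock Perfectoid covers of abelian varieties and the weight-monodromy conjecture.
\newblock arXiv:2303.05610.

\end{thebibliography}

\end{document}
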